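\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Gri}{Griffiths' Vanishing Theorem}
\newtheorem*{CSb}{Caviglia-Sbarra's Bound}
\numberwithin{equation}{theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[equation]{Claim}

\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}

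\begin{document}

\title{Castelnuovo-Mumford regularity of Cohen-Macaulay schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\nP^n$ be a locally Cohen-Macaulay scheme of pure codimension $c$ cut out by equations of degree at most $d$. We prove that its Castelnuovo-Mumford regularity is $O(d^c)$, in every characteristic and with no other assumption on the singularities. In characteristic zero the bound is independent of the dimension of $X$. The exponent $c$ is optimal whenever the dimension and the codimension are at least two. For an arbitrary homogeneous ideal we obtain a bound which is doubly exponential only in the dimension of the non-Cohen-Macaulay locus.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $S$ be the homogeneous coordinate ring of $\nP^n$ over an algebraically closed field $k$, with irrelevant ideal $\fm$. Fix an ideal $I\subset S$ generated by forms of degrees $d=d_1\geq d_2\geq\cdots\geq d_t$, and suppose that it defines a nonempty subscheme $X$ of codimension $c\geq1$ and dimension $r=n-c$. A basic problem, put forward by Bayer and Mumford \cite{BM}, is to decide which geometric properties of $X$ keep the Castelnuovo-Mumford regularity small in terms of the $d_i$.

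The known answers lie at two extremes. For a nonsingular complex variety, Bertram, Ein and Lazarsfeld \cite{BEL} showed that $\reg X$ is at most
$$b:=\sum_{i=1}^c d_i-c+1.$$
This linear bound was carried over to local complete intersections with rational singularities by Chardin and Ulrich \cite{CU}, and to log canonical pairs $(\nP^n,cX)$ by de Fernex and Ein \cite{dFE}. Niu \cite{Niu} unified these results by computing the Grauert-Riemenschneider sheaf of a generic link. His hypothesis is that the multiplier ideal $\sI(\nP^n,(c-1)X)$ be trivial away from a suitable set of dimension at most one. It restricts the singularities severely.

At the other extreme, with no hypothesis on $X$, Caviglia and Sbarra \cite{CS} proved
$$\reg I\leq\big(d^c+(d-1)c+1\big)^{2^r}.$$
The refinements in \cite{CF}, \cite{CFN} and \cite{CD} are also doubly exponential in $r$, and the ideals of Mayr and Meyer \cite{MM} show that doubly exponential growth does occur (cf.\ \cite{BM}).

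Between the two extremes sits the class of locally Cohen-Macaulay schemes. It is the natural class for liaison, since it is preserved by every link, and it contains all local complete intersections and all varieties with rational singularities. As far as we know, only the general bounds were available for it. In this paper we determine the order of growth of the regularity on this class.

Let $Z\subset X$ be the closed set whose closed points $p$ are those with $\depth\sO_{X,p}<r$. We call it the {\em non-Cohen-Macaulay locus}; it includes the components of $X$ of dimension less than $r$. Put $\delta=\dim Z$, with $\delta=-1$ if $Z$ is empty. In the latter case we simply say that $X$ is Cohen-Macaulay. Besides $b$ we need the number
$$a:=\big(d_1\cdots d_c-\deg X\big)+\frac12\,d_1\cdots d_{c-1}\sum_{i=1}^{c-1}(d_i-1).$$
Its first summand is the degree of a link of $X$ via a complete intersection of type $(d_1,\dots,d_c)$. Notice that
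$$b\leq cd\qquad\text{and}\qquad 0\leq a\leq\frac{c+1}{2}\,d^c.$$
Our main result is the following vanishing theorem.

\begin{theorem}\label{mthm}
For every $i$ with $\max\{\delta,0\}\leq i\leq r+1$ one has
$$H^i_\fm(S/I)_m=0\qquad\text{if}\quad m+i\geq b+(r+1-i)(a-1).$$
Furthermore, the following bounds hold.
\begin{itemize}
\item[(1)] If $\delta\leq1$, then $\reg X\leq b+ra$.
\item[(2)] If $\delta\leq0$, then $\reg I\leq b+(r+1)a$.
\item[(3)] If $X$ is Cohen-Macaulay and $k$ has characteristic zero, then $\reg X\leq b+a$.
\end{itemize}
\end{theorem}

The scheme $X$ may be nonreduced and the ideal $I$ need not be saturated. Statement (1) covers, for instance, every integral threefold and every normal irreducible fourfold. By \cite{BS}, statement (2) also bounds the degrees in a reduced reverse lexicographic Gr\"obner basis of $I$ in general coordinates. The proof bounds the Hartshorne-Rao modules from below as well, which gives a constraint on a whole liaison class (Corollary \ref{rao}).

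The passage from the linear order of $b$ to the order $d^c$ of $a$ cannot be avoided.

\begin{theorem}\label{sharp}
Fix $c\geq2$ and $r\geq2$. In any characteristic and for all sufficiently large $d$, there is a Cohen-Macaulay scheme $X\subset\nP^{r+c}$ of dimension $r$, cut out by equations of degree at most $d$, such that
$$\reg X\geq\frac{d^c}{3r\cdot c!}.$$
\end{theorem}

Hence for $c,r\geq2$ the largest regularity of a Cohen-Macaulay scheme has order exactly $d^c$. In the remaining cases it is linear in $d$ (Remark \ref{small}). Our examples are nonreduced, and we do not determine the optimal exponent for reduced schemes.

For an arbitrary ideal the same method locates the source of doubly exponential growth: in the upper exponent, the dimension of $X$ can be replaced by that of $Z$.

\begin{theorem}\label{general}
Assume that $\delta\geq0$ and set $B=(c+1)d^{c+1}$. Then
$$\reg I\leq\big(2B^{\,n-\delta}\big)^{2^\delta}.$$
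\end{theorem}

Let us describe the idea. We begin as in the construction of a generic link, but stop after $c-1$ equations and project the resulting complete intersection onto $\nP^{r+1}$. The ideal of $X$ becomes a sheaf which is locally free off the image of $Z$. After a twist by $b$ it is globally generated and has degree $a$. By Cramer's rule, multiplication by a determinant of its sections factors through a free module, and this lets us restrict its cohomology injectively to complete intersections of degree $a$ forms.

Several ingredients have a history. Vector bundles obtained by projecting to $\nP^{r+1}$ were used by Lazarsfeld \cite{L87}. Bounding regularity through annihilators of local cohomology is the method of Nagel and Schenzel \cite{NS} and of Hoa and Miyazaki \cite{HM}; the point here is to produce annihilators of the optimal degree from the equations. Our examples place a module on a thickened linear space, in the manner of Ullery \cite{U}.

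The paper is arranged as follows. Section 2 contains the algebraic tools. Theorems \ref{mthm} and \ref{general} are proved in Section 3, and the examples are built in Section 4.

\section{Complete intersections, local cohomology and determinants}

\noindent We keep the notation of the introduction. Modules are finitely generated and graded, and maps preserve degrees. Recall that
$$\reg I=1+\max\{m+i\mid H^i_\fm(S/I)_m\neq0,\ i\geq0\},$$
and that $\reg X:=\reg\sI_X$ is given by the same formula with $i\geq1$. The {\em Hartshorne-Rao modules} of $X$ are
$$H^i_\fm(S/I)=\bigoplus_m H^i(\nP^n,\sI_X(m)),\qquad 1\leq i\leq r.$$
Local cohomology is unchanged by restricting scalars along a finite map of graded rings, so we write $\fm$ for every irrelevant ideal that occurs.

The first two lemmas are standard.

\begin{lemma}\label{gens}
There are generators $f_1,\dots,f_t$ of $I$, with $\deg f_i=d_i$, such that $f_1,\dots,f_c$ is a regular sequence.
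\end{lemma}

\begin{proof}
Suppose that $i\leq c$ and that $f_1,\dots,f_{i-1}$ is already a regular sequence. An associated prime of this sequence has height $i-1<c$. It is therefore different from $\fm$ and misses some $f_j$ with $j\geq i$, so it does not contain $S_{d_i-d_j}f_j$. Thus for general forms $\lambda_j$ of degree $d_i-d_j$ the element $f_i+\sum_{j>i}\lambda_jf_j$ lies in none of these primes. We replace $f_i$ by this element and continue.
\end{proof}

We fix such generators from now on.

\begin{lemma}\label{noether}
Let $j$ be $c-1$ or $c$. Put $T=S/(f_1,\dots,f_j)$ and $\sigma=\sum_{i=1}^j(d_i-1)$, and let $A\subset S$ be the polynomial ring on $n-j+1$ general linear forms.
\begin{itemize}
\item[(1)] The $A$-module $T$ is free of rank $d_1\cdots d_j$. The degrees of a basis lie between $0$ and $\sigma$, and their average is $\sigma/2$.
\item[(2)] Let $\pi:X\to\Proj A=\nP^{n-j}$ be the induced finite morphism. Then $\pi_*\sO_X$ has projective dimension at most $c-j$ at a closed point $x$ if and only if $x\notin\pi(Z)$.
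\end{itemize}
\end{lemma}

\begin{proof}
The ring $T$ is Cohen-Macaulay and $A$ is a Noether normalization of it, so $T$ is free over $A$. The degrees of a basis are counted by the palindromic polynomial $\prod_{i\leq j}(1+u+\cdots+u^{d_i-1})$. This gives (1). If $x\in\pi(X)$, then by the Auslander-Buchsbaum formula the projective dimension in (2) equals $n-j-\min_{\pi(p)=x}\depth\sO_{X,p}$. Otherwise the stalk is zero. As $r=n-c$, statement (2) follows.
\end{proof}

In the rest of this section $A=k[x_0,\dots,x_N]$ is any standard graded polynomial ring.

\begin{definition}
A form $\Delta\in A_\alpha$ is {\em stably zero} on an $A$-module $F$ if the multiplication map $\Delta:F(-\alpha)\to F$ factors through a free $A$-module.
\end{definition}

These forms are the homogeneous elements of an ideal. If $\Delta$ is stably zero on $F$, then it is stably zero on $F^*=\Hom_A(F,A)$.

\begin{lemma}\label{restrict}
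Let $\Delta_1,\dots,\Delta_s$ be a regular sequence in $A$ of forms of degree $\alpha>0$ which are stably zero on $F$. Then the natural map
$$H^q_\fm(F)\longrightarrow H^q_\fm\big(F/(\Delta_1,\dots,\Delta_s)F\big)$$
is injective for $q\leq N+1-s$.
\end{lemma}

\begin{proof}
Write $A^{(j)}=A/(\Delta_1,\dots,\Delta_j)$ and $F^{(j)}=F\otimes_AA^{(j)}$, and let $1\leq j\leq s$. Tensoring the given factorization of $\Delta_j$ with $A^{(j-1)}$ we obtain maps
$$F^{(j-1)}(-\alpha)\stackrel{\theta}{\longrightarrow}L\longrightarrow F^{(j-1)}$$
with composite $\Delta_j$, where $L$ is a free $A^{(j-1)}$-module. Although $\Delta_j$ may be a zerodivisor on $F^{(j-1)}$, it is a nonzerodivisor on $L$. Hence $\theta$ vanishes on every element annihilated by $\Delta_j$, and so the inclusion $\Delta_jF^{(j-1)}\subset F^{(j-1)}$ factors through $L$.

The depth of $L$ is $N+2-j>q$, so $H^q_\fm(L)=0$. Thus the first map in the exact sequence
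$$H^q_\fm(\Delta_jF^{(j-1)})\longrightarrow H^q_\fm(F^{(j-1)})\longrightarrow H^q_\fm(F^{(j)})$$
is zero and the second is injective. Composing these injections proves the lemma.
\end{proof}

\begin{proposition}\label{vanish}
Let $F$ be an $A$-module and $e$ an integer such that $F/AF_e$ has finite length. Let $\alpha>0$ and let $\fd\subset A_\alpha$ be a vector space of forms which are stably zero on $F$. If $0\leq s\leq N$ and the ideal $\fd A$ has height at least $s$, then
$$H^{N+1-s}_\fm(F)_m=0\qquad\text{for } m\geq e+s\alpha-N.$$
\end{proposition}

\begin{proof}
General elements $\Delta_1,\dots,\Delta_s$ of $\fd$ form a regular sequence in $A$. Set $\overline A=A/(\Delta_1,\dots,\Delta_s)$, $\overline F=F\otimes_A\overline A$ and $q=\dim\overline A=N+1-s\geq1$. The map $F_e\otimes_k\overline A(-e)\to\overline F$ has a cokernel of finite length. On $\overline A$-modules the functor $H^q_\fm$ is right exact and vanishes on modules of finite length. Therefore $H^q_\fm(\overline F)$ is a quotient of $F_e\otimes_kH^q_\fm(\overline A)(-e)$. The canonical module of $\overline A$ is $\overline A(s\alpha-N-1)$, so $H^q_\fm(\overline A)$ is zero in degrees at least $s\alpha-N$. We conclude by Lemma \ref{restrict}.
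\end{proof}

Stably zero forms are supplied by determinants.

\begin{lemma}\label{cramer}
Let $F$ be a torsion free $A$-module of rank $\rho>0$ generated in degrees at most $0$, and write $(\wedge^\rho F)^{**}\simeq A(\alpha)$. Let $\fd\subset A_\alpha$ be the image of $\wedge^\rho_kF_0$. Then
\begin{itemize}
\item[(1)] every element of $\fd$ is stably zero on $F$;
\item[(2)] $\fd$ has no base point where the sheaf $\widetilde F$ on $\nP^N$ is locally free;
\item[(3)] $\fd$ annihilates $F^*/A(F^*)_\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Denote by $\det:\wedge^\rho F\to A(\alpha)$ the natural map, and by $p:F_0\otimes_kA\to F$ the multiplication. For (1) and (3) it is enough to treat $\Delta=\det(v_1,\dots,v_\rho)$ with $v_j\in F_0$. Define
$$\theta:F(-\alpha)\longrightarrow F_0\otimes_kA,\qquad \theta(v)=\sum_{j=1}^\rho v_j\otimes\det(v_1,\dots,v_{j-1},v,v_{j+1},\dots,v_\rho).$$
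Cramer's rule says that $p\circ\theta=\Delta$ over the fraction field of $A$. Since $F$ is torsion free, this holds on $F$, which proves (1). Dually $\theta^*\circ p^*=\Delta$ on $F^*$, and the image of $\theta^*$ is generated by elements of $(F^*)_\alpha$. This proves (3).

Finally, $F_0$ generates $\widetilde F$. At a point where $\widetilde F$ is locally free we may choose $v_1,\dots,v_\rho\in F_0$ giving a basis of the fiber, and their determinant does not vanish there.
\end{proof}

We close the section with the two results which we quote.

\begin{Gri}[{\cite[Section 7.3.A]{L04}}]
Let $E$ be a globally generated vector bundle and $L$ an ample line bundle on a nonsingular projective variety $P$ in characteristic zero. Then $H^i(P,\omega_P\otimes E\otimes\det E\otimes L)=0$ for $i>0$.
\end{Gri}

\begin{CSb}[{\cite{CS}}]
Let $J$ be a homogeneous ideal of height $h\leq n$ in a polynomial ring in $n+1$ variables over a field, generated in degrees at most $B$. Then $\reg J\leq(B^h+(B-1)h+1)^{2^{n-h}}$.
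\end{CSb}

\section{Regularity and the non-Cohen-Macaulay locus}

\noindent We first attach to $I$ a module to which Section 2 applies. The number of equations divided out matters here. With $c-1$ of them, the module has rank at most $d^{c-1}$ and its determinant has degree of order $d^c$.

\begin{proposition}\label{module}
Let $T$, $A$ and $\pi:X\to\nP^{r+1}$ be as in Lemma \ref{noether} with $j=c-1$, and consider the $A$-module
$$F:=\big(I/(f_1,\dots,f_{c-1})\big)(b)$$
with associated sheaf $\sF$ on $\nP^{r+1}$.
\begin{itemize}
\item[(1)] $F$ is torsion free of rank $\rho=d_1\cdots d_{c-1}$ and is generated in degrees at most $0$.
\item[(2)] $(\wedge^\rho F)^{**}\simeq A(a)$.
\item[(3)] $\sF$ is locally free outside $\pi(Z)$.
\item[(4)] For $i\leq r+1$ and all $m$ there is an injection $H^i_\fm(S/I)_m\hookrightarrow H^{i+1}_\fm(F)_{m-b}$.
\end{itemize}
\end{proposition}

\begin{proof}
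Put $\sigma=\sum_{i<c}(d_i-1)$, so that $b=\sigma+d_c$. All four statements are read off from the exact sequence of $A$-modules
\begin{equation}\label{seq}
0\longrightarrow F(-b)\longrightarrow T\longrightarrow S/I\longrightarrow0.
\end{equation}

The middle term is free of rank $\rho$. The last term is torsion, because $\dim S/I=r+1$ and $\dim A=r+2$. Hence $F$ is torsion free of rank $\rho$. As an ideal of $T$, the module $F(-b)$ is generated by $f_c,\dots,f_t$, which have degree at most $d_c$. Since $T$ is generated over $A$ in degrees at most $\sigma$, we get (1).

The torsion sheaf $\pi_*\sO_X$ on $\nP^{r+1}$ has the Hilbert polynomial of $X$, so its first Chern class is $\deg X$. By Lemma \ref{noether} the first Chern class of $\widetilde T$ is $-\rho\sigma/2$. Therefore
$$c_1(\sF)=\rho(\sigma+d_c)-\frac{\rho\sigma}{2}-\deg X=a.$$
A reflexive module of rank one over $A$ is free, so (2) follows.

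Statement (3) follows from \eqref{seq} and Lemma \ref{noether}(2). Statement (4) follows from \eqref{seq} and the vanishing of $H^i_\fm(T)$ for $i\leq r+1$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{mthm}}]
Let $F$ be as in Proposition \ref{module}, put $N=r+1$, and let $\fd\subset A_a$ be the nonzero space given by Lemma \ref{cramer}.

\begin{claim}\label{claimF}
If $\max\{\delta,0\}\leq i\leq N$, then $H^{i+1}_\fm(F)_l=0$ for $l\geq(N-i)a-N$.
\end{claim}

\textit{Proof of Claim \ref{claimF}.} If $a=0$, then $1$ is stably zero on $F$, so $F$ is a summand of a free module and hence free. Its generators have degree at most $0$, and the claim is clear. Suppose that $a>0$. The base locus of $\fd$ is contained in $\pi(Z)$, which has dimension $\delta$. So $\fd A$ has height at least $N-\delta\geq N-i$. The claim is now Proposition \ref{vanish} with $e=0$, $\alpha=a$ and $s=N-i$.

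\medskip
By Proposition \ref{module}(4) and the claim, $H^i_\fm(S/I)_m=0$ for $m-b\geq(N-i)a-N$. This inequality is the same as $m+i\geq b+(N-i)(a-1)$, and the vanishing statement is proved. If $\delta\leq1$ it applies to $1\leq i\leq r+1$ and gives (1). If $\delta\leq0$ it applies to $0\leq i\leq r+1$ and gives (2).

Under the assumptions of (3), the sheaf $\sF$ is a globally generated vector bundle on $\nP^N$ with determinant $\sO(a)$. For $i\geq1$, Griffiths' theorem gives
$$H^{i+1}_\fm(F)_l=H^i(\nP^N,\sF(l))=0\qquad\text{for }l\geq a-N.$$
If $1\leq i\leq N$ and $m+i\geq b+a$, then $m-b\geq a-N$ and so $H^i_\fm(S/I)_m=0$. Thus $\reg X\leq b+a$.
\end{proof}

\begin{remark}
Take $I=fJ$, where $f$ is a nonconstant form and $J$ is generated by a regular sequence of $n+1$ forms of degree $e$. Here $c=1$, $r=n-1$, $a=e$ and $b=\deg f+e$. The module $H^0_\fm(S/I)=(S/J)(-\deg f)$ ends exactly in degree $b+(r+1)(a-1)-1$. So the vanishing range in Theorem \ref{mthm} is attained, and the bound in (2), unlike that in (3), has to grow with the dimension.
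\end{remark}

Applying the same argument to the dual module, we obtain a substitute for Kodaira vanishing.

\begin{corollary}\label{rao}
Assume that $X$ is Cohen-Macaulay and let $1\leq i\leq r$. If $H^i(\nP^n,\sI_X(m))\neq0$, then
$$b-(i+1)a\leq m\leq b+(r+1-i)a-r-2.$$
In particular, each Hartshorne-Rao module of $X$ is concentrated in at most $(r+2)a$ consecutive degrees.
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{mthm}. For the lower bound keep the notation of its proof. We may assume $a>0$, since otherwise $F$ is free and the modules in question vanish. Now $\sF$ is a vector bundle and $\fd$ has no base point. By Lemma \ref{cramer}, the elements of $\fd$ are stably zero on $F^*$ and $F^*/A(F^*)_a$ has finite length. Proposition \ref{vanish}, applied to $F^*$ with $e=\alpha=a$ and $s=i$, gives
$$H^{N-i}(\nP^N,\sF^*(l))=0\qquad\text{for }l\geq(i+1)a-N.$$
By Serre duality $H^i(\nP^N,\sF(l))=0$ for $l<-(i+1)a$. It remains to use Proposition \ref{module}(4).
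\end{proof}

\begin{remark}
Up to shifts, duals and reindexing, the Hartshorne-Rao modules of a Cohen-Macaulay scheme depend only on its liaison class. Suppose that one of them is nonzero in two degrees which differ by $w$. Then Corollary \ref{rao} shows that a member of the class can be cut out in degree at most $d$ only if $(r+2)(c+1)d^c>2w$.
\end{remark}

The modules $H^i_\fm(S/I)$ with $i<\delta$ are not reached by Theorem \ref{mthm}. To treat them we embed them in the cohomology of a scheme of dimension $\delta$.

\begin{proposition}\label{reduce}
Assume that $\delta\geq0$ and set $B=(c+1)d^{c+1}$. There is an ideal $J\supset I$ of height $n-\delta$, generated in degrees at most $B$, such that the natural map $H^i_\fm(S/I)\to H^i_\fm(S/J)$ is injective for $i\leq\delta+1$.
\end{proposition}

\begin{proof}
This time take $T$, $A$ and $\pi:X\to\nP^r$ as in Lemma \ref{noether} with $j=c$. Multiplication by $f_{c+1},\dots,f_t$ gives a free presentation over $A$
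$$\bigoplus_{i>c}T(-d_i)\stackrel{\varphi}{\longrightarrow}T\longrightarrow S/I\longrightarrow0.$$
The entries of $\varphi$ have degree at most $c(d-1)+d$, and its rank $u$ is at most $d^c$. Hence its $u\times u$ minors have degree at most $B$. Let $\fd$ be the degree $B$ part of the ideal which they generate. The base locus of $\fd$ is the set where $\pi_*\sO_X$ is not locally free, namely $\pi(Z)$.

\begin{claim}\label{claimM}
Every element of $\fd$ is stably zero on the $A$-module $S/I$.
\end{claim}

\textit{Proof of Claim \ref{claimM}.} It suffices to consider a $u\times u$ minor $\Delta$. After reordering the bases write
$$\varphi=\begin{pmatrix}\varphi_{11}&\varphi_{12}\\ \varphi_{21}&\varphi_{22}\end{pmatrix},\qquad \Delta=\det\varphi_{11},\qquad \psi=\begin{pmatrix}\adj\varphi_{11}&0\\0&0\end{pmatrix},$$
where $\psi$ has the shape of the transpose of $\varphi$. The minors of size $u+1$ vanish, which gives $\varphi_{21}(\adj\varphi_{11})\varphi_{12}=\Delta\varphi_{22}$. Therefore $\varphi\psi\varphi=\Delta\varphi$. So the map $\Delta-\varphi\psi:T(-\deg\Delta)\to T$ is zero on the image of $\varphi$ and induces a map $(S/I)(-\deg\Delta)\to T$. Its composite with $T\to S/I$ is $\Delta$, as claimed.

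\medskip
The ideal $\fd A$ has height $s=r-\delta$. Choose a regular sequence $\Delta_1,\dots,\Delta_s$ of $A$ inside $\fd$ and put $J=I+(\Delta_1,\dots,\Delta_s)$. The ring $S/J$ is finite over $A/(\Delta_1,\dots,\Delta_s)$, which has dimension $\delta+1$, and the scheme defined by $J$ contains $Z$. Thus $J$ has height $n-\delta$. The injectivity for $i\leq r+1-s=\delta+1$ is Lemma \ref{restrict}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{general}}]
Let $J$ be as in Proposition \ref{reduce} and put $h=n-\delta$. Since $(B-1)h+1\leq B^h$, the bound of Caviglia and Sbarra gives $\reg J\leq(2B^h)^{2^\delta}$. Suppose that $H^i_\fm(S/I)_m\neq0$. If $i\leq\delta+1$, then $H^i_\fm(S/J)_m\neq0$ and so $m+i<\reg J$. If $i\geq\delta+2$, then Theorem \ref{mthm} and the inequalities $a,b\leq B$ give
$$m+i<b+(r-\delta-1)a\leq hB\leq B^h.$$
In both cases $m+i<(2B^h)^{2^\delta}$, which proves the theorem.
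\end{proof}

\section{Cohen-Macaulay schemes of large regularity}

\noindent In this section $A=k[x_0,\dots,x_r]$ with $r\geq2$. We need a line bundle on $\nP^r$ with a small linear presentation whose generators miss sections in high degree. Linear matrices of constant rank of essentially this size were constructed by Westwick \cite{W}. We give a version which works in every characteristic.

\begin{proposition}\label{matrix}
For every integer $\ell\geq2$ there is an exact sequence on $\nP^r$
$$\sO(-1)^{\ell r+r+1}\stackrel{\varphi}{\longrightarrow}\sO^{\ell r+1}\stackrel{\gamma}{\longrightarrow}\sO(\ell)\longrightarrow0$$
such that the ideal $G\subset A$ generated by the entries of $\gamma$ satisfies $(A/G)_{2\ell-2}\neq0$.
\end{proposition}

\begin{proof}
Choose $q\in k^*$ whose multiplicative order is infinite or larger than $\ell r$. For $x=(x_0,\dots,x_r)$ define polynomials in a variable $z$ by
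$$f_x(z)=\sum_{i=0}^rx_iz^i,\qquad g_x(z)=\prod_{i=0}^{\ell-1}f_x(q^iz).$$
Consider the linear map
$$L_x(g)=f_x(z)g(qz)-f_x(q^\ell z)g(z)$$
from polynomials of degree at most $\ell r$ to polynomials of degree at most $\ell r+r$. Its matrix is linear in $x$, and $L_x(g_x)=0$.

Let $x\neq0$, so that $g_x\neq0$. If $L_x(g)=0$, then the rational function $g/g_x$ is invariant under $z\mapsto qz$. It has degree at most $\ell r$, while the orbit of a nonzero point has more than $\ell r$ elements. Hence it is constant. So the kernel of $L_x$ is spanned by $g_x$ for every $x\neq0$, and the sequence
$$0\longrightarrow\sO(-\ell)\stackrel{g_x}{\longrightarrow}\sO^{\ell r+1}\stackrel{L_x}{\longrightarrow}\sO(1)^{\ell r+r+1}$$
is exact on every fiber. Its dual is the required sequence, and $G$ is generated by the coefficients of $g_x$.

Setting $x_3=\cdots=x_r=0$ maps $G$ onto the corresponding ideal for $r=2$ and the same $q$. Thus it suffices to prove $(A/G)_{2\ell-2}\neq0$ when $r=2$. In this case the coefficients of $1$ and of $z^{2\ell+2}$ in $L_x(g)$ vanish identically, so two columns of $\varphi$ are zero. Delete them. The remaining square matrix has constant corank one, so its kernel is a line bundle, whose degree we find by comparing first Chern classes. We obtain an exact sequence on $\nP^2$
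$$0\longrightarrow\sO(-\ell-1)\longrightarrow\sO(-1)^{2\ell+1}\longrightarrow\sO^{2\ell+1}\stackrel{\gamma}{\longrightarrow}\sO(\ell)\longrightarrow0.$$
Let $\sK=\ker\gamma$ and twist by $\ell-2$. Line bundles on $\nP^2$ have no $H^1$, and $H^2(\sO(\ell-3))=0$. Therefore
$$(A/G)_{2\ell-2}\simeq H^1(\sK(\ell-2))\simeq H^2(\sO(-3))\neq0.\qedhere$$
\end{proof}

\begin{proposition}\label{example}
Let $s,e\geq1$ and $\ell\geq2$ be integers with $\ell r+1\leq\binom{s+c-1}{c-1}$. Then there is a Cohen-Macaulay scheme $X\subset\nP^{r+c}$ of dimension $r$, cut out by equations of degree at most $s+e$, such that $H^1(\sI_X(m))\neq0$ for $m=s-e\ell$ and for $m=s+e(\ell-2)$.
\end{proposition}

\begin{proof}
Let $\varphi'=(\varphi'_{ij})$ and $G'$ be obtained from $\varphi$ and $G$ by the substitution $x_i\mapsto x_i^e$. Let $C$ be the cokernel of
$$\varphi':A(-e)^{\ell r+r+1}\longrightarrow A^{\ell r+1}.$$
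Pulling back the sequence of Proposition \ref{matrix}, we see that $\widetilde C\simeq\sO(e\ell)$ and that the image of $C\to\bigoplus_mH^0(\widetilde C(m))=A(e\ell)$ is $G'(e\ell)$. Hence
\begin{equation}\label{h1C}
H^1_\fm(C)\simeq(A/G')(e\ell).
\end{equation}
The ring $A/G'$ is nonzero in degree $0$. It is also nonzero in degree $e(2\ell-2)$, because $A$ is a free module over $k[x_0^e,\dots,x_r^e]$ with $1$ as part of a basis.

Now let $S=A[y_1,\dots,y_c]$ and choose distinct monomials $\mu_0,\dots,\mu_{\ell r}$ of degree $s$ in the variables $y_i$. Define $I\subset S$ to be the ideal generated by
\begin{itemize}
\item[(a)] the monomials of degree $s+1$ in the $y_i$;
\item[(b)] the monomials of degree $s$ in the $y_i$ other than $\mu_0,\dots,\mu_{\ell r}$;
\item[(c)] the forms $\sum_i\varphi'_{ij}\mu_i$, one for each column of $\varphi'$.
\end{itemize}
All of these have degree at most $s+e$. Decomposing by the degree in the $y_i$, we find an isomorphism of $A$-modules
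$$S/I\simeq\Big(\bigoplus_{j<s}A(-j)^{\binom{j+c-1}{c-1}}\Big)\oplus C(-s).$$
The associated sheaf on $\nP^r$ is locally free. So the scheme $X$ defined by $I$ is finite and flat over $\nP^r$, and it is therefore Cohen-Macaulay of pure dimension $r$. By \eqref{h1C},
$$H^1(\sI_X(m))=H^1_\fm(S/I)_m\simeq(A/G')_{m-s+e\ell}.$$
The two stated values of $m$ correspond to the degrees $0$ and $e(2\ell-2)$ of $A/G'$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{sharp}}]
For large $d$ apply Proposition \ref{example} with
$$e=\Big\lceil\frac dc\Big\rceil,\qquad s=d-e,\qquad \ell=\Big\lfloor\frac1r\Big(\binom{s+c-1}{c-1}-1\Big)\Big\rfloor.$$
As $c\geq2$, the number $\ell$ tends to infinity with $d$, and
$$\reg X>e(\ell-2)=\big(1+o(1)\big)\Big(1-\frac1c\Big)^{c-1}\frac{d^c}{r\cdot c!}.$$
The theorem follows since $(1-1/c)^{c-1}>1/3$.
\end{proof}

\begin{remark}
In these examples the first Hartshorne-Rao module is also nonzero in degree $s-e\ell$, which is negative of order $d^c$. So for $c,r\geq2$ and $i=1$, both ends of the interval in Corollary \ref{rao} have the correct order of magnitude.
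\end{remark}

\begin{remark}\label{small}
The conditions on $c$ and $r$ in Theorem \ref{sharp} are necessary. A Cohen-Macaulay scheme with $c=1$ is a hypersurface, so $\reg X\leq d$. If $r=0$, then $\reg X\leq b$ by Theorem \ref{mthm}. If $r=1$, let $V$ be the curve defined by $f_1,\dots,f_c$. The sheaf $\sI_V$ is $b$-regular, and $\sI_X/\sI_V$ is a quotient of a sum of copies of $\sO_V(-d)$. Since $H^1$ is right exact on a curve, we get $\reg X\leq b+d$.
\end{remark}

\end{document}
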